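# Energy quantization for sign-changing solutions of the Moser–Trudinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an $H^1_0$-bounded sequence of solutions of $-\Delta u=\lambda h\,ue^{u^2}$ in a smooth bounded planar domain, with $\lambda$ bounded, loses energy only in integer multiples of $4\pi$. No assumption is made on sign, symmetry or nodal domains. This was known for positive solutions and for certain radial ones. We also show that the weak limit vanishes at every blow-up point. For the nonlinearity $\lambda ue^{u^2+|u|^p}$, we prove a conjecture of Grossi, Mancini, Naimen and Pistoia in arbitrary smooth bounded domains.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a smooth bounded domain. We consider solutions of
$$-\Delta u_n=\lambda_nh_n\,u_ne^{\varphi_n(|u_n|)},\qquad u_n\in H^1_0(\Omega),\qquad \int_\Omega|\nabla u_n|^2\le\Lambda, \tag{1.1}$$
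under the following assumptions.

- **(H1)** $0<\lambda_n\to\lambda\in[0,\infty)$. The $h_n$ are uniformly Lipschitz and converge uniformly to a function $h$ that is positive on $\overline\Omega$.
- **(H2)** The $\varphi_n\in C([0,\infty))\cap C^1((0,\infty))$ converge locally uniformly on $[0,\infty)$, and $\varphi_n'(t)/(2t)\to1$ as $t\to\infty$, uniformly in $n$.

The case $\varphi_n(t)=t^2$ is the Moser–Trudinger equation. A much studied perturbation is
$$\varphi_n(t)=t^2+at^{p_n},\qquad a\in\mathbb R,\quad p_n\to p\in(0,2).\tag{1.2}$$

### Previous results

Let $u_0$ denote the weak limit. For **positive** solutions, Druet [D] proved that $\|\nabla u_n\|_2^2\to\|\nabla u_0\|_2^2+4\pi N$ with $N$ an integer, extending work of Adimurthi and Struwe [AS]. For $\varphi_n=t^2$, Druet and Thizy [DT] showed that positive blow-up forces $\lambda=0$ and occurs at distinct points. Quantization fails for Palais–Smale sequences [CT].

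Sign-changing solutions behave differently. Grossi and Naimen [GN] found bubble towers. Martinazzi, Thizy and Vétois [MTV] constructed clusters of arbitrarily many bubbles over a nonzero weak limit. Grossi, Mancini, Naimen and Pistoia [GMNP] constructed blow-up for (1.2), with $a=1$ and $p_n\downarrow1$, at points where $|u_0|>1/2$. They conjectured that this threshold is essential [GMNP, Remark 1.2].

To my knowledge, the best classification of sign-changing blow-up is Naimen's [N]. It treats **radial** solutions in a disc with a fixed number of nodal domains, for (1.2) with $h_n=1$, $a>0$ and $p<3/2$. In that setting he proves the energy identity, precise rates, and the conjecture in the form $|u_0(0)|\ge a/2$.

For the Lane–Emden equation with large exponent, Wang, Wei, Wu and Zhao [WWWZ] recently obtained bubble trees for sign-changing solutions. There, singular Liouville bubbles with non-quantized mass do occur [GGP]. The main task here is to exclude them.

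### New results

**Theorem A.** *Assume (1.1), (H1) and (H2). Along a subsequence, $u_n\rightharpoonup u_0$, where $u_0$ solves the limit equation, and there are $N\ge0$ and points $\xi_1,\dots,\xi_N\in\overline\Omega$, not necessarily distinct, such that*
$$|\nabla u_n|^2dx\rightharpoonup|\nabla u_0|^2dx+4\pi\sum_{j=1}^N\delta_{\xi_j}\quad\text{as measures on }\overline\Omega .$$
*In particular,*
$$\int_\Omega|\nabla u_n|^2\to\int_\Omega|\nabla u_0|^2+4\pi N.$$
*Moreover, $u_n\to u_0$ in $C^1_{\rm loc}(\overline\Omega\setminus\{\xi_1,\dots,\xi_N\})$, and there are $y_{j,n}\to\xi_j$ and $\mu_{j,n}\to0$ with*
$$-u_n\Delta u_n=-u_0\Delta u_0+\sum_{j=1}^N\frac{4\mu_{j,n}^2}{(\mu_{j,n}^2+|x-y_{j,n}|^2)^2}+o(1)\quad\text{in }L^1(\Omega).\tag{1.3}$$

**Theorem B.** *In Theorem A, suppose that $\varphi_n$ is given by (1.2) and that $\lambda>0$.*

- *(a) If $a=0$ or $p<1$, then $u_0(\xi_j)=0$ for every $j$.*
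- *(b) If $p_n\ge1$ and $p=1$, then $|u_0(\xi_j)|\ge|a|/2$ for every $j$.*
- *(c) If $a\ne0$ and $p>1$, then $N=0$, so $u_n\to u_0$ in $C^1(\overline\Omega)$.*
- *(d) If $a\ge0$, $N\ge1$ and $u_0\equiv0$, then $\lambda$ is a Dirichlet eigenvalue of $-\Delta\psi=\lambda h\psi$.*

Part (b) proves the conjecture of [GMNP], in Naimen's form, without symmetry. The examples of [MTV] have limit energy $\|\nabla u_0\|_2^2+4\pi N$ and concentrate at a zero of $u_0$. Theorems A and B(a) show that both features are forced.

### Method

We adapt the scheme that Chen, Li and Zou [CLZ] used for positive solutions of the planar Lane–Emden system. Following Ren and Wei [RW], they define the concentration set by a mass threshold and the Brezis–Merle inequality, rather than by induction on bubbles. They determine the local masses from the Pohozaev identity, and only afterwards deduce decay estimates.

We apply this scheme at every scale. Their lower bound on the local mass uses positivity, and here masses of opposite signs can cancel. We replace it by a new identity, Proposition 4, obtained by integrating the Pohozaev identity over all smaller scales. It leaves only two possible values for the mass of a cluster. This excludes both singular bubbles and neck energy.

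Estimates like those of Lemma 2 are due to Druet [D] for positive solutions. The rescaling in Lemma 6 comes from [AS]. Comparing radial and angular energy on annuli is familiar from harmonic maps, and moving the Pohozaev centre near the boundary appears in [RoW].

We use standard elliptic theory, the bound $C/|x-y|$ for the gradient of the Green function of $\Omega$, and the following two results.

- **[BM]** If $-\Delta v=g$ in $B_r$ and $v=0$ on $\partial B_r$, then $\int_{B_r}\exp(\beta|v|/\|g\|_1)\le C_\beta r^2$ for $0<\beta<4\pi$. Consequently, distributional solutions of $-\Delta v=be^{2v}$, with $b$ constant and $e^{2v}\in L^1_{\rm loc}$, are smooth.
- **[CL]** If $b>0$, $-\Delta v=be^{2v}$ in $\mathbb R^2$ and $e^{2v}\in L^1(\mathbb R^2)$, then $be^{2v(\zeta)}=4\mu_0^2/(\mu_0^2+|\zeta-\zeta_0|^2)^2$ for some $\mu_0>0$ and $\zeta_0\in\mathbb R^2$.

## 2. The concentration set

We usually omit the index $n$ and take $n$ large. Constants $C,c>0$ do not depend on $n$. By Trudinger's inequality, $u\in W^{2,q}(\Omega)$ for all $q<\infty$. Set
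$$G(t)=\int_0^tse^{\varphi(s)}ds,\qquad f=\lambda_nh_nue^{\varphi(|u|)},\qquad F=\lambda_nh_nG(|u|),\qquad E=uf .$$
Extend $u,f,F,E$ by zero outside $\Omega$. Then $E,F\ge0$ and $\int E\le\Lambda$.

Fix $t_0\ge2$ such that $t\le\varphi'(t)\le3t-2/t$ for $t\ge t_0$. By (H2), uniformly in $n$,
$$\varphi(s)\le\varphi(t)+C\ \ (s\le t),\qquad G\le Ce^{\varphi},\qquad 2G(t)e^{-\varphi(t)}\to1\ \ (t\to\infty).\tag{2.1}$$

Let $D=2\operatorname{diam}\Omega$. For a large fixed $A$, the equation
$$\lambda_nr^2\,\Gamma(r)^2e^{\varphi(\Gamma(r))}=A\tag{2.2}$$
defines $\Gamma(r)\ge2t_0$ for $0<r\le D$. This is roughly the height of a bubble of radius $r$. Differentiation gives
$$-r(\Gamma^2)'=\frac{4\Gamma}{\varphi'(\Gamma)+2/\Gamma}\in[1,4].$$
Hence $\sqrt r\,\Gamma(r)$ is increasing, and for $s<r\le D$,
$$1\le\frac{\Gamma(s)^2-\Gamma(r)^2}{\log(r/s)}\le4,\qquad \frac{\Gamma(s)^2-\Gamma(r)^2}{\log(r/s)}\to2\ \text{ as }r\to0,\tag{2.3}$$
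uniformly in $s$ and $n$. Splitting a ball into $\{|u|>\Gamma(r)\}$ and its complement gives
$$\int_{B_r(x)}|f|\le\frac C{\Gamma(r)},\qquad\int_{B_r(x)}F\le\frac C{\Gamma(r)^2}.\tag{2.4}$$

**Lemma 1.** *If $r\le D$ and $\int_{B_r(x)}E\le1$, then $u(x)^2\le\Gamma(r)^2+C$.*

*Proof.* Let $U=u^2-\Gamma(r)^2$. Since $u^2$ is $C^1$ across $\partial\Omega$, we have $-\Delta U\le2E$ in $\mathbb R^2$. By (2.2) and the choice of $t_0$,
$$cU_+\le r^2E\le Ce^{3U_+/2}.$$
For $s\in\{r,r/2\}$, let $v_s\ge0$ solve $-\Delta v_s=2E$ in $B_s(x)$ with zero boundary values. The function $U-v_s$ is subharmonic, and $\int_{B_r(x)}U_+\le Cr^2$. The mean value inequality gives $U\le v_s+C$ in $B_{s/2}(x)$.

By [BM] with $\beta=6$, $\int_{B_r(x)}e^{3v_r}\le Cr^2$. Thus $\|E\|_{L^2(B_{r/2}(x))}\le C/r$. This gives $v_{r/2}\le C$, so $U(x)\le C$. ∎

**Lemma 2.** *There is a nonempty set $X=X_n\subset\overline\Omega$ of at most $\Lambda+1$ points such that, with $\rho=\operatorname{dist}(\cdot,X)$,*
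$$u^2\le\Gamma(\rho)^2+C,\qquad|\nabla u|\le\frac C{\rho\,\Gamma(\rho)}\qquad\text{on }\overline\Omega\setminus X.$$

*Proof.* Let $R(x)$ be the largest $r\le D$ with $\int_{B_r(x)}E\le1$. This function is positive and 1-Lipschitz. Choose $x_k$ successively to minimize $R$ on the compact set
$$\{x\in\overline\Omega:\ |x-x_i|\ge2R(x)\text{ for all }i<k\},$$
as long as this set is nonempty. The radii $R(x_k)$ are nondecreasing, so the balls $B_{R(x_k)}(x_k)$ are disjoint. For $k\ge2$, the integral of $E$ over the $k$-th ball is $1$. The process therefore stops after at most $\Lambda+1$ steps.

Let $X=\{x_k\}$. Then $\rho<2R$ on $\overline\Omega$. Lemma 1 with $r=\rho(x)/2$, together with (2.3), gives the first estimate.

Now put $r=\rho(x)$. On $B_{r/2}(x)$ the first estimate gives $|f|\le C/(r^2\Gamma(r))$. Using Green's formula, and (2.4) on dyadic annuli,
$$|\nabla u(x)|\le C\int\frac{|f(y)|}{|x-y|}dy\le C\sum_{k\ge0,\ 2^kr\le D}\frac1{2^kr\,\Gamma(2^kr)}\le\frac C{r\Gamma(r)}\sum_{k\ge0}2^{-k/2}.\qquad∎$$

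Define
$$Q=e^{\varphi(|u|)-\varphi(\Gamma(\rho))}=A^{-1}\lambda_n\rho^2\Gamma(\rho)^2e^{\varphi(|u|)} .$$
By Lemma 2 and (2.1),
$$Q\le C,\qquad E+\Gamma(\rho)|f|+\Gamma(\rho)^2F\le CQ\rho^{-2}.\tag{2.5}$$
For $0<\varepsilon\le\frac12$ we have $\varphi(\Gamma)-\varphi((1-\varepsilon)\Gamma)\ge\varepsilon\Gamma^2/2$. So (2.3) gives
$$Q\le C\rho^{\varepsilon/2}\quad\text{wherever }|u|\le(1-\varepsilon)\Gamma(\rho).\tag{2.6}$$
Since $\#X$ is bounded, we also have $\int\psi(\rho)\,dx\le C\int_0^\infty\psi(s)s\,ds$ for $\psi\ge0$, and $\int_{B_s(x)}\rho^{\beta-2}\le C_\beta s^\beta$ for $0<\beta\le2$. We use these two facts without comment.

## 3. Two identities for the local mass

Given a centre $z$, let $\bar u(s)$ be the mean of $u$ on $\partial B_s(z)$, and put
$$m(s)=\int_{B_s(z)}f,\qquad P(s)=\int_{B_s(z)}F .$$
For $Z=x-x_0$ and a Lipschitz domain $\omega\subset\Omega$, the Pohozaev identity reads
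$$\int_\omega(2+Z\cdot\nabla\log h_n)F=\int_{\partial\omega}\Big((Z\cdot\nabla u)\,\partial_\nu u+\big(F-\tfrac12|\nabla u|^2\big)Z\cdot\nu\Big).\tag{3.1}$$

**Lemma 3.** *Let $0\le s_1<s_2$, $\overline{B_{s_2}(z)}\subset\Omega$ and $\mathcal A=\{s_1<|x-z|<s_2\}$. Suppose that $|x-z||\nabla u|\le\eta$ on $\mathcal A$, $\int_{B_{s_2}(z)}|f|\le\eta$ and $P(s_2)\le\eta^2$. Then*
$$\int_{s_1}^{s_2}|m^2-8\pi P|\frac{ds}s\le C\eta^2,\qquad\int_{\mathcal A}|\nabla u|^2=4\int_{s_1}^{s_2}P\,\frac{ds}s+O(\eta^2).$$

*Proof.* Let $v=u-\bar u(|x-z|)$. Then $|v|\le\pi\eta$ on $\mathcal A$, and $v$ has mean zero on each circle. Therefore
$$\int_{\mathcal A}|\nabla v|^2=\int_{\mathcal A}\nabla u\cdot\nabla v=\int_{\mathcal A}fv+\int_{\partial\mathcal A}v\,\partial_\nu u\le C\eta^2 .$$
Since $\bar u'(s)=-m(s)/(2\pi s)$, identity (3.1) on $B_s(z)$ with $x_0=z$ gives
$$\Big|\frac{m(s)^2}{2\pi}-4P(s)\Big|\le s\int_{\partial B_s(z)}(|\nabla v|^2+2F)+CsP(s).$$
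Integrating against $ds/s$ proves the first claim. The second follows from
$$\int_{\mathcal A}|\nabla u|^2=\int_{s_1}^{s_2}\frac{m^2}{2\pi}\frac{ds}s+\int_{\mathcal A}|\nabla v|^2.\qquad∎$$

Call a radius $r$ **clean** for $z\in X$ if $B_{2r}(z)\subset\Omega$ and no $x\in X$ satisfies $r/2<|x-z|<2r$. Call a ball $B$ **$\eta$-controlled** if
$$\rho|\nabla u|\le\eta\ \text{ on }B\cap\Omega,\qquad\int_B|f|\le\eta,\qquad\int_BF\le\eta^2 .$$
By Lemma 2 and (2.4), every ball $B_r(z)$ with $z\in X$ and $r\le D$ is $C/\Gamma(r)$-controlled.

**Proposition 4.** *If $r$ is clean for $z\in X$ and $B=B_r(z)$ is $\eta$-controlled, then*
$$\bar u(r)\,m(r)=\int_B\Big(E-4F\log\frac r\rho\Big)dx+O(\eta^2).\tag{3.2}$$

*Proof.* Let $Y=X\cap B$. On $B$ we have $\rho=\operatorname{dist}(\cdot,Y)\le r$, and on $\partial B$ we have $\rho\ge r/2$. Hence $|u-\bar u(r)|+r|\nabla u|\le C\eta$ on $\partial B$. Multiplying the equation by $u$ gives
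$$\int_B|\nabla u|^2=\int_BE-\bar u(r)m(r)+O(\eta^2).$$
It remains to prove
$$\int_B|\nabla u|^2=4\int_BF\log\frac r\rho+O(\eta^2).\tag{3.3}$$

Consider the set of scales
$$T=(0,r/4)\setminus\bigcup_{y\ne y'\in Y}\big[\tfrac14|y-y'|,\,2|y-y'|\big].$$
It has boundedly many components, and $\int_{(0,r)\setminus T}ds/s\le C$. For $s\in T$, each distance between points of $Y$ is either less than $s/2$ or greater than $4s$. Thus $|y-y'|<s/2$ is an equivalence relation on $Y$. It is the same relation for all $s$ in a component $I$ of $T$. Choose a set $Y_I$ of representatives, and consider the annuli
$$\mathcal A(I,y)=\{x:|x-y|\in I\}\subset B,\qquad y\in Y_I .$$
On $\mathcal A(I,y)$ we have $|x-y|/2\le\rho(x)\le|x-y|$.

These annuli are disjoint. Indeed, suppose $x$ lies in two of them, at distances $s,s'$ from their centres $y,y'$. Then $s/s'\in[\frac12,2]$. Different components of $T$ are separated by a factor of at least $8$, so $s$ and $s'$ lie in the same component. Now $|y-y'|\le3s$ forces $y=y'$.

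If $x\in B$ and $[\rho(x),2\rho(x)]\subset T$, then $x$ lies in one of the annuli: take the representative of the point of $Y$ nearest to $x$. The set of $s\le r$ with $[s,2s]\not\subset T$ has bounded $ds/s$-measure. Since $|\nabla u|\le\eta/\rho$, the part of $B$ outside the annuli has Dirichlet energy $O(\eta^2)$.

Apply Lemma 3, with $2\eta$, to each annulus. For $s\in I$, let $U_s$ be the disjoint union of the balls $B_s(y)$, $y\in Y_I$. We obtain
$$\int_B|\nabla u|^2=4\int_T\Big(\int_{U_s}F\Big)\frac{ds}s+O(\eta^2).$$
Finally, $B\cap\{\rho<s/2\}\subset U_s\subset B\cap\{\rho<s\}$. So for $x\in B\setminus X$,
$$\int_T\mathbf 1_{U_s}(x)\frac{ds}s=\log\frac r{\rho(x)}+O(1).$$
Fubini's theorem gives (3.3). ∎

**Corollary 5.** *Let $s_n\to0$ and fix $L>1$. If all radii in $[s_n,Ls_n]$ are clean for $z_n\in X_n$, then*
$$\limsup_{n\to\infty}\int_{s_n}^{Ls_n}\big|\Gamma(s)^2m(s)^2-4\pi\,\bar u(s)m(s)\big|\frac{ds}s\le C,$$
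*where $C$ does not depend on $L$ or on the sequence $s_n$.*

*Proof.* Let $s\in[s_n,Ls_n]$ and $B=B_s(z_n)$. All error terms below are uniform in $s$. We claim that
$$\int_B|E-2F\,\Gamma(\rho)^2|\to0.$$
Fix $\varepsilon\in(0,\frac12]$. By (2.5) and (2.6), the set $\{|u|\le(1-\varepsilon)\Gamma(\rho)\}$ contributes at most $C_\varepsilon s^{\varepsilon/2}$. On the rest of $B$, $|u|\to\infty$ uniformly and $1-\varepsilon\le|u|/\Gamma(\rho)\le1+o(1)$. There, (2.1) bounds the integrand by $(C\varepsilon+o(1))E$. This proves the claim.

In particular, $\int_BF\,\Gamma(\rho)^2$ is bounded. By (2.3),
$$4\int_BF\log\frac s\rho=2\int_BF\big(\Gamma(\rho)^2-\Gamma(s)^2\big)+o(1)=\int_BE-2\Gamma(s)^2P(s)+o(1).$$
Proposition 4 now gives
$$\bar u(s)m(s)=2\Gamma(s)^2P(s)+o(1).$$
The integrand in the statement is therefore $\Gamma(s)^2|m^2-8\pi P|+o(1)$. Apply Lemma 3 with $\eta=C/\Gamma(Ls_n)$, and use $\Gamma(s_n)/\Gamma(Ls_n)\to1$. ∎

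## 4. Proof of Theorem A

A **bubble** is a sequence $(y_n,\mu_n)$, with $y_n\in\Omega$ and $0<\mu_n\to0$, such that
$$\mu_n^2E(y_n+\mu_n\zeta)\to\frac4{(1+|\zeta|^2)^2}$$
locally uniformly outside a finite set. The limit has integral $4\pi$.

### 4.1. Blow-up limits

**Lemma 6.** *Let $x_n\in\overline\Omega\setminus X$ satisfy $r_n:=\rho(x_n)\to0$ and $|u(x_n)|/\Gamma(r_n)\to w\in(0,1]$. Along a subsequence, the domains $(\Omega-x_n)/r_n$ exhaust $\mathbb R^2$, and*
$$\rho(x_n+r_n\zeta)/r_n\to\tau(\zeta):=\operatorname{dist}(\zeta,S)$$
*for a finite nonempty set $S$. Moreover, one of the following holds.*

*(i) For some $\zeta_0\in\mathbb R^2$ and $\mu_0>0$, the sequence $(x_n+r_n\zeta_0,\ \mu_0r_n)$ is a bubble.*

*(ii) For some $S'\subset S$ and $C_0>0$,*
$$\frac{Q(x_n+r_n\zeta)}{Q(x_n)}\to C_0\,\tau(\zeta)^2\prod_{\sigma\in S'}|\zeta-\sigma|^{-4w^2}\qquad(\zeta\notin S).$$

*Proof.* Pass to a subsequence along which each point of $(X-x_n)/r_n$ converges or tends to infinity. Let $S$ be the set of finite limits. Then $\tau(0)=1$. Put $g_n=u(x_n)$, which may have either sign, and
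$$v_n(\zeta)=g_n\big(u(x_n+r_n\zeta)-g_n\big).$$
By Lemma 2 and (2.3), on each fixed ball and for large $n$,
$$|\nabla v_n(\zeta)|\le Cr_n/\rho(x_n+r_n\zeta),$$
with $C$ independent of the ball. Also $v_n(0)=0$. So along a subsequence $v_n\to v$ locally uniformly off $S$ and weakly in $W^{1,3/2}_{\rm loc}(\mathbb R^2)$, with $|\nabla v|\le C/\tau$. Outside the rescaled domains, $v_n=-g_n^2\to-\infty$. These domains therefore cannot approach a half-plane, and they exhaust $\mathbb R^2$.

By (2.5), we may assume $r_n^2E(x_n)\to b\in[0,\infty)$. By (H2),
$$\varphi(|u(x_n+r_n\zeta)|)-\varphi(|g_n|)\to2v(\zeta)\tag{4.1}$$
locally uniformly off $S$. Hence both $-\Delta v_n$ and $r_n^2E(x_n+r_n\,\cdot)$ converge there to $be^{2v}$, and $\int be^{2v}\le\Lambda$. By (2.4), $\Delta v_n$ is bounded in $L^1_{\rm loc}(\mathbb R^2)$. It thus converges as a measure, and
$$-\Delta v=be^{2v}+\sum_{\sigma\in S}k_\sigma\delta_\sigma,\qquad k_\sigma\in\mathbb R.$$

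Fix $\sigma\in S$ and $z_n\in X$ with $(z_n-x_n)/r_n\to\sigma$. Fix a small $s_2>0$. For every $s_1\in(0,s_2)$, all radii in $[s_1r_n,s_2r_n]$ are clean for $z_n$ when $n$ is large. For $0<s\le s_2$, with centre $z_n$,
$$\frac{\bar u(sr_n)}{g_n}\to1,\qquad\frac{\Gamma(sr_n)^2}{g_n^2}\to\frac1{w^2},\qquad g_nm(sr_n)\to k(s):=k_\sigma+\int_{B_s(\sigma)}be^{2v}.$$
Apply Corollary 5 and Fatou's lemma, and then let $s_1\to0$. We get
$$\int_0^{s_2}\big|w^{-2}k(s)^2-4\pi k(s)\big|\frac{ds}s<\infty .$$
Since $k(s)\to k_\sigma$ as $s\to0$, it follows that
$$k_\sigma\in\{0,\,4\pi w^2\}.$$
Let $S'=\{\sigma:k_\sigma\ne0\}$.

Suppose $b>0$. Then $w=1$, by (2.5) and (2.6). If $\sigma\in S'$, the function $v+2\log|\zeta-\sigma|$ is superharmonic near $\sigma$, hence locally bounded below. This gives $e^{2v}\ge c|\zeta-\sigma|^{-4}$ near $\sigma$, contradicting integrability. So $S'=\emptyset$, and [BM] and [CL] give (i).

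Suppose $b=0$. Then $v+2w^2\sum_{\sigma\in S'}\log|\zeta-\sigma|$ is harmonic in $\mathbb R^2$ and its gradient tends to zero at infinity. It is therefore constant. Together with (4.1) and the definition of $Q$, this gives (ii). ∎

### 4.2. A maximal family of bubbles

Call bubbles $(y_j,\mu_j)$, $1\le j\le N$, **separated** if
$$\frac{\mu_j\mu_k}{\mu_j^2+\mu_k^2+|y_j-y_k|^2}\to0\qquad(j\ne k).$$
For such a family, put
$$\ell_j=(\mu_j^2+|x-y_j|^2)^{1/2},\qquad W_j=\frac{\mu_j\,\rho}{\ell_j^2},\qquad W_0=\rho,\qquad W=\max_{0\le j\le N}W_j .$$
Partition $\Omega$ into measurable sets $\Omega_0,\dots,\Omega_N$ with $W=W_j$ on $\Omega_j$.

Since $E\le C\rho^{-2}$, the definition of a bubble gives $\rho(y_j)\le C\mu_j$. Hence
$$\rho\le C\ell_j .\tag{4.2}$$
Along a subsequence, $\rho(y_j+\mu_j\zeta)/\mu_j$ converges to the distance from a finite set. Fix $\zeta$ outside that set, and let $x=y_j+\mu_j\zeta$. Then $W_j(x)$ has a positive limit, while $W_0(x)\to0$. For $k\ne0,j$, (4.2) gives $\ell_k(x)\ge c_\zeta\mu_j$. It follows that $\ell_k(x)^2\ge c_\zeta(\mu_j^2+\mu_k^2+|y_j-y_k|^2)$, so $W_k(x)\to0$. Consequently,
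$$\mu_j^2\,(E\mathbf 1_{\Omega_j})(y_j+\mu_j\zeta)\to\frac4{(1+|\zeta|^2)^2}\quad\text{for a.e. }\zeta.\tag{4.3}$$
Fatou's lemma gives $4\pi N\le\Lambda$.

We now fix a subsequence and a separated family for which $N\ge0$ is maximal among all subsequences. We may assume that $y_j\to\xi_j$, and that $u_n\to u_0$ weakly in $H^1_0$ and almost everywhere.

**Proposition 7.** *With $\kappa=1/20$, we have $Q\le CW^\kappa$ on $\overline\Omega\setminus X$.*

*Proof.* For fixed $n$, the function $Q/W^\kappa$ tends to zero at $X$, so it attains its maximum at some $x_n\notin X$. Suppose that the maxima tend to infinity along a subsequence.

Since $Q\le C$, we have $W(x_n)\to0$, and so $r_n=\rho(x_n)\to0$. By (2.6) with $\varepsilon=1/10$, we have $|u(x_n)|>\frac9{10}\Gamma(r_n)$. Along a further subsequence, Lemma 6 applies with $w\ge9/10$.

In case (i), the new bubble is separated from each of the old ones. Otherwise, for some $j$ and along a subsequence, $\mu_j$ would be comparable to $r_n$ and $|y_j-x_n|=O(r_n)$, which would give $W_j(x_n)\ge c$. So case (i) contradicts the maximality of $N$.

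In case (ii), let $x=x_n+r_n\zeta$ with $\zeta\notin S$. By (4.2),
$$\ell_j(x_n)\le\ell_j(x)+r_n|\zeta|\le\ell_j(x)\big(1+Cr_n|\zeta|/\rho(x)\big).$$
The choice of $x_n$ gives $Q(x)/Q(x_n)\le(W(x)/W(x_n))^\kappa$. In the limit,
$$C_0\,\tau(\zeta)^2\prod_{\sigma\in S'}|\zeta-\sigma|^{-4w^2}\le\tau(\zeta)^\kappa\Big(1+\frac{C|\zeta|}{\tau(\zeta)}\Big)^{2\kappa}.$$
If $S'=\emptyset$, this fails as $|\zeta|\to\infty$. If $\sigma\in S'$, it fails as $\zeta\to\sigma$, because $4w^2-2>1>\kappa$. ∎

### 4.3. Conclusion

Since $\int_{\{|u|>t\}}|f|\le\Lambda/t$, the functions $f$ converge in $L^1$. So $u_0$ solves the limit equation, and $u_0\in W^{2,q}(\Omega)$ for all $q<\infty$. Also $E\to E_0:=-u_0\Delta u_0$ almost everywhere.

On $\Omega_0$, Proposition 7 and (2.5) give $E\le C\rho^{\kappa-2}$, which is bounded in $L^q$ for some $q>1$. Moreover $\mathbf 1_{\Omega_0}\to1$ almost everywhere in $\Omega$, because $W_j/W_0\to0$ away from $\xi_j$. By Vitali's theorem, $E\mathbf 1_{\Omega_0}\to E_0$ in $L^1$.

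For $j\ge1$, the left side of (4.3) is at most
$$C\tilde\rho^{\,\kappa-2}(1+|\zeta|^2)^{-\kappa},$$
where $\tilde\rho$ is the distance to $(X-y_j)/\mu_j$. These majorants are locally bounded in $L^q$ for some $q>1$. Summing over dyadic annuli shows that their integrals over $\{|\zeta|>t\}$ are $O(t^{-\kappa})$. Hence (4.3) holds in $L^1(\mathbb R^2)$. This proves (1.3).

For $\psi\in C^1(\overline\Omega)$ we have
$$\int\psi|\nabla u_n|^2=\int\psi E-\int u_n\nabla u_n\cdot\nabla\psi,$$
and the same identity holds for $u_0$. Passing to the limit gives the convergence of the energy measures.

Finally, on a compact subset of $\overline\Omega\setminus\{\xi_1,\dots,\xi_N\}$, (1.3) allows us to apply Lemma 1 with a fixed radius $r$. There $|f|\le C/(r^2\Gamma(r))\le C$, and elliptic estimates give $C^1$ convergence. Theorem A is proved. ∎

## 5. Proof of Theorem B

Assume (1.2), $\lambda>0$ and $N\ge1$. Let $\xi$ be one of the points $\xi_j$. After relabelling along a subsequence, $(y_1,\mu_1)$ has the largest scale among the bubbles converging to $\xi$. Put
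$$\mu=\mu_1,\qquad\gamma=\Gamma(\mu)\to\infty,$$
and choose $z\in X$ with $|z-y_1|\le C\mu$. Since $\lambda>0$, we have $\Gamma(s)^2\sim2\log(1/s)$ as $s\to0$. Thus $\Gamma(\sqrt\mu)\ge\gamma/2$, and $\mu$ decays faster than every power of $1/\gamma$.

### Step 1. Improved estimates

Fix a small $R_0$ such that $\overline{B_{3R_0}(\xi)}$ contains no $\xi_j\ne\xi$. By (4.2), $W\le C\rho$ on the part of this ball where $\rho\ge\sqrt\mu$. Proposition 7 gives
$$Q\le C\rho^\kappa\quad\text{on }\Omega\cap B_{3R_0}(\xi)\cap\{\rho\ge\sqrt\mu\}.\tag{5.1}$$
The set $\{\rho<\sqrt\mu\}$ is a union of boundedly many balls, to which (2.4) applies. So for $x\in\Omega\cap B_{R_0}(\xi)$ and $s\le2R_0$,
$$\int_{B_s(x)}|f|\le C(\gamma^{-1}+s^\kappa),\qquad\int_{B_s(x)}F\le C(\gamma^{-2}+s^\kappa).\tag{5.2}$$
Also $\rho^2|f|\le C(\gamma^{-1}+\rho^\kappa)$ in $B_{3R_0}(\xi)$. Repeat the Green function estimate of Lemma 2 with these bounds. The region $|y-x|>R_0$ contributes $O(1)$ to $|\nabla u(x)|$, and we obtain
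$$\rho|\nabla u|\le C(\gamma^{-1}+\rho^\kappa)\quad\text{in }\Omega\cap B_{R_0}(\xi).\tag{5.3}$$

Define
$$H=\{x\in\Omega:\ 0<\rho<\sqrt\mu,\ \ Q\ge\Gamma(\rho)^{-4}\}.$$
Since $-s(\Gamma^2)'\ge1$,
$$\int_{(\Omega\cap\{\rho<\sqrt\mu\})\setminus H}\frac Q{\rho^2}\le C\int_0^{\sqrt\mu}\frac{ds}{s\,\Gamma(s)^4}\le\frac C{\gamma^2}.\tag{5.4}$$
On $H$ we have $\Gamma(\rho)\ge\gamma/2$ and $|\log Q|\le C\log\Gamma(\rho)$. Hence $|u|/\Gamma(\rho)\to1$ uniformly on $H$. The definition of $Q$ gives
$$2\log\frac1\rho=\varphi(|u|)+2\log\Gamma(\rho)-\log Q+O(1).\tag{5.5}$$

Take a closed disc $K\subset B_1(0)$ that avoids the finitely many exceptional points of the first bubble and the limit points of $(X-y_1)/\mu$. On $y_1+\mu K$, $\rho$ is comparable to $\mu$ and $\mu^2E\ge c$. Hence $Q\ge c$ there, so this set lies in $H$. On it, $F\sim E/(2\gamma^2)$. Thus
$$\int_{H\cap B_\mu(y_1)}F\ge c\gamma^{-2}.\tag{5.6}$$

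Next, $(t/\varphi')'=O(1/t)$ for large $t$. One integration by parts gives
$$\frac{G(t)}{te^{\varphi(t)}}=\frac1{\varphi'(t)}+O(t^{-3}).$$
Therefore $E-2F\varphi(|u|)=-\theta(|u|)\,|f|$ on $H$, where
$$\theta(t)=\frac{2\varphi-t\varphi'}{\varphi'}+O(t^{-1})=(1+o(1))\,a\Big(1-\frac p2\Big)t^{p_n-1}+O(t^{-1})\tag{5.7}$$
as $t,n\to\infty$.

### Step 2. Distance from the boundary

*Claim. If $\varepsilon=\varepsilon_n\to0$, $\mu=o(\varepsilon^2)$ and $B_{2\varepsilon}(z)$ is $C/\gamma$-controlled, then $\operatorname{dist}(z,\partial\Omega)\ge\varepsilon^3$ for large $n$.*

Suppose not, and let $\hat z\in\partial\Omega$ be nearest to $z$. Since $\#X$ is bounded, there is an interval $[s_1,s_2]\subset[\varepsilon^2,\varepsilon]$ with $s_2/s_1\to\infty$ such that no point of $X$ has distance from $\hat z$ in $[s_1/2,2s_2]$.

On $\mathcal A=\Omega\cap\{s_1<|x-\hat z|<s_2\}$ we have $|x-\hat z||\nabla u|\le C/\gamma$. Each of these circles meets $\partial\Omega$, so $|u|\le C/\gamma$ on $\mathcal A$. Multiplying the equation by $u$ gives $\int_{\mathcal A}|\nabla u|^2\le C\gamma^{-2}$. Hence, for some $s\in[s_1,s_2]$,
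$$s\int_{\Omega\cap\partial B_s(\hat z)}(|\nabla u|^2+F)=o(\gamma^{-2}).$$
Apply (3.1) on $\Omega\cap B_s(\hat z)$ with $Z=x-\hat z-s\nu(\hat z)$. On $\partial\Omega\cap B_s(\hat z)$ we have $Z\cdot\nu=-s+O(s^2)<0$, and the boundary integrand equals $\frac12(Z\cdot\nu)|\nabla u|^2\le0$. It follows that $\int_{B_s(\hat z)}F=o(\gamma^{-2})$. Since $B_\mu(y_1)\subset B_s(\hat z)$, this contradicts (5.6).

### Step 3. Proof of (a), (b) and (c)

Take $\varepsilon=\gamma^{-2/\kappa}$. By (5.2) and (5.3), the ball $B_{2\varepsilon}(z)$ is $C/\gamma$-controlled. By Step 2 and the bound on $\#X$, the range $[\varepsilon^5,\varepsilon^4]$ contains an interval $[s_1,s_2]$ of radii clean for $z$, with $s_2/s_1\to\infty$. Lemma 3 gives a radius $r$ in this interval with
$$m(r)^2=8\pi P(r)+o(\gamma^{-2}).$$
Let $B=B_r(z)$. By (5.6),
$$\frac c\gamma\le|m(r)|\le\int_B|f|\le\frac C\gamma.\tag{5.8}$$

We next identify the limit of $\bar u(r)$. For $s\le R_0/4$, (5.3) gives
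$$\int_s^{2s}|\bar u'|\le\frac1{2\pi s}\int_{B_{2s}(z)}|\nabla u|\le C(\gamma^{-1}+s^\kappa).$$
Summing dyadically, $|\bar u(r)-\bar u(s)|\le C\gamma^{-1}\log\gamma+Cs^\kappa$ for each fixed small $s$. Let $n\to\infty$, using Theorem A, and then let $s\to0$. We obtain $\bar u(r)\to u_0(\xi)$.

By (5.1) and (5.4), $\int_{B\setminus H}Q\rho^{-2}\le C\gamma^{-2}$. Also $0\le\log(r/\rho)\le\Gamma(\rho)^2$ in $B$. So by (2.5), the set $B\setminus H$ contributes $O(\gamma^{-2})$ to the integrals of $E$, $|f|$ and $F\log(r/\rho)$.

On $B\cap H$, (5.5) and $|\log r|\le C\log\gamma$ give
$$2\log(r/\rho)=\varphi(|u|)+O(\log|u|).$$
There we also have $F\log|u|=o(|f|)$ uniformly. Proposition 4 and (5.7) now yield
$$\bar u(r)\,m(r)=-(1+o(1))\,a\Big(1-\frac p2\Big)\int_{B\cap H}|u|^{p_n-1}|f|+o(\gamma^{-1}).\tag{5.9}$$
By (5.8),
$$1-o(1)\le\frac1{|m(r)|}\int_{B\cap H}|f|\le C .$$

Divide (5.9) by $m(r)$, and recall that $\inf_H|u|\to\infty$. The left side tends to $u_0(\xi)$.

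- If $a=0$ or $p<1$, the right side tends to zero. This proves (a).
- If $p_n\ge1$ and $p=1$, its absolute value is at least $|a|/2-o(1)$. This proves (b).
- If $a\ne0$ and $p>1$, its absolute value tends to infinity, which is impossible. This proves (c).

### Step 4. Proof of (d)

Let $a\ge0$ and $u_0\equiv0$, and suppose that $\lambda$ is not an eigenvalue. Choose $\xi$ so that $\mu$ is the largest scale of all the bubbles. Then $Q\le C\rho^\kappa$ on all of $\Omega\cap\{\rho\ge\sqrt\mu\}$. Write
$$f=Vu+f_1,\qquad V=\lambda_nh_ne^{\varphi(|u|)}\mathbf 1_{\{\rho\ge\sqrt\mu\}},\qquad f_1=f\mathbf 1_{\{\rho<\sqrt\mu\}}.$$
We have $\|f_1\|_1\le C/\gamma$, $|f_1|\le C/(\gamma\rho^2)$ and $0\le V\le C\rho^{\kappa-2}$. Since $u_0\equiv0$, $V\to\lambda h$ in $L^q(\Omega)$ for all $1\le q<2/(2-\kappa)$.

Let $t=8/\kappa$, with conjugate exponent $t'$. The operator $(-\Delta-\lambda h)^{-1}$ is bounded from $L^{t'}$ to $L^\infty$, hence by duality from $L^1$ to $L^t$. Therefore
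$$\|u\|_t\le C\|V-\lambda h\|_{t'}\|u\|_t+C/\gamma,$$
and so $\|u\|_t\le C/\gamma$. Hölder's inequality gives
$$\int V|u|\le\frac C\gamma,\qquad\int Vu^2\le\frac C{\gamma^2},\qquad\int_{B_{\rho(x)/2}(x)}\frac{V|u|}{|x-y|}\,dy\le\frac{C\rho(x)^{\kappa-1-2/t}}\gamma\le\frac C{\gamma\rho(x)}.$$
On $\{\rho\ge\sqrt\mu\}$ we have $F\le CVu^2$. Together with (2.4) and Green's formula, these bounds show that every ball is $C/\gamma$-controlled.

If $\operatorname{dist}(z,\partial\Omega)\to0$ along a subsequence, Step 2 with $\varepsilon^3=\operatorname{dist}(z,\partial\Omega)+\mu$ gives a contradiction. So $z$ stays away from the boundary, and it has a clean radius $r\ge c$. We have $|m(r)|\le C/\gamma$ and $|\bar u(r)|\le\|\nabla u\|_1/(2\pi r)\le C/\gamma$. Proposition 4 gives
$$\int_{B_r(z)}\Big(E-4F\log\frac r\rho\Big)\ge-\frac C{\gamma^2}.\tag{5.10}$$

Outside $H$ the integrand is at most $E$. The integral of $E$ there is $O(\gamma^{-2})$, by (5.4) and the bound on $\int Vu^2$. On $H$, (5.5) and $Q\le C$ give
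$$2\log(r/\rho)\ge\varphi(|u|)+2\log\gamma-C.$$
Since $a\ge0$, (5.7) gives $E-2F\varphi(|u|)\le C|f|/|u|\le CF$ on $H$. So the integrand on $H$ is at most $(C-4\log\gamma)F$. By (5.6), the left side of (5.10) is at most $(C-c\log\gamma)\gamma^{-2}$. This contradicts (5.10) for large $n$, and Theorem B is proved. ∎
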